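\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\F{\mathbb{F}}\def\A{\mathbb{A}}\def\T{\mathbb{T}}
\def\cO{\mathcal{O}}\def\cG{\mathcal{G}}\def\cH{\mathcal{H}}\def\cK{\mathcal{K}}
\def\cP{\mathcal{P}}\def\cR{\mathcal{R}}\def\cS{\mathcal{S}}\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}\def\fn{\mathfrak{n}}\def\bd{\mathbf{d}}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\Lie{\operatorname{Lie}}
\def\Sym{\operatorname{Sym}}\def\Ext{\operatorname{Ext}}\def\End{\operatorname{End}}
\def\diag{\operatorname{diag}}\def\ev{\mathrm{ev}}\def\Per{\mathrm{Per}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Quaternionic congruences beyond the totally real case}
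\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We construct congruences between cusp forms on $\GL_2$ over a number field and
cohomology classes of the base change of the quaternion algebra ramified at $\ell$ and
$\infty$. If the field has one complex place, every cusp form of parallel weight at least
two has an $\ell$-adic Jacquet--Langlands transfer, with no condition at $\ell$ and no
increase of level outside $\ell$. Over an arbitrary number field the same holds provided
that one toric period is non-zero.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about moving a system of Hecke eigenvalues from $\GL_2$ to a quaternion
algebra by congruences. Changing the algebra is a basic step in level optimization:
Fujiwara \cite{Fu} obtains Mazur's principle in even degree from an algebra ramified at
the place to be removed. The Jacquet--Langlands correspondence permits such a change only
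where the representation is square integrable. Over $\Q$, Serre \cite{Se} found that this
restriction disappears at $\ell$ if one works modulo $\ell$. We prove a theorem of this
kind over fields for which $\GL_2$ has no Shimura variety.
\medskip

Let $F$ be a number field and $\ell$ a prime, and fix $\C\simeq\C_\ell$. Let $B$ be the
quaternion algebra over $\Q$ ramified at $\ell$ and $\infty$, with a maximal order
$\cO_B$, and put
$$D=B\otimes_\Q F,\qquad K_\ell^0=(\cO_B\otimes\cO_F\otimes\Z_\ell)^\times .$$
The algebra $D$ ramifies exactly at the real places and at the places above $\ell$ of odd
local degree. We write $S_K$ for the locally symmetric orbifold of $D^\times$ of level
$K=K^\ell K_\ell$. If $E_0$ is a supersingular elliptic curve with $\End E_0=\cO_B$, then
$K^0_\ell$ acts on the invariant differentials of top degree on $\cO_F\otimes E_0$ by a
character $\bar\omega:K_\ell^0\to\bar\F_\ell^\times$.

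Let $\pi$ be a cuspidal representation of $\GL_2(\A_F)$ of conductor $\fn$. Let $\T$ be
the spherical Hecke algebra at all places prime to $\fn\ell$, and $\lambda_\pi$ its
character on $\pi$. Coefficients are taken in the integer ring $\cO$, with uniformizer
$\varpi$, of a large enough finite extension of $W(\bar\F_\ell)[1/\ell]$. The level outside
$\ell$ will always be that of the newvector, $K^\ell=K_1(\fn)^\ell$.

\begin{thm}[Theorem A]\label{thmA}
Assume that
\begin{itemize}
\item[A-1)] $\pi$ has parallel weight $k\geq2$,
\item[A-2)] the number $r_2$ of complex places of $F$ is one.
\end{itemize}
Then the following hold.
\begin{enumerate}
\item For every prime $\ell$ there are an open subgroup $K_\ell\subset K^0_\ell$, an
integer $e$, a projective system $(W_N)$ of smooth $\cO[K_\ell]$-modules of finite length
over $\cO$, and compatible classes $\xi_N\in H^{r_2}(S_K,W_N)$ such that
$$t\,\xi_N=\lambda_\pi(t)\,\xi_N\quad(t\in\T),\qquad
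\operatorname{Ann}_{\cO}(\xi_N)\subset\varpi^{N-e}\cO .$$
\item For $\ell$ in a set of primes of density one, there is a non-zero class in
$H^{r_2}(S_{K^\ell K^0_\ell},\bar\omega^k)$ on which $\T$ acts by
$\lambda_\pi\bmod\varpi$.
\end{enumerate}
\end{thm}

In (1) the prime $\ell$ may be $2$ or ramify in $F$, the components of $\pi$ above $\ell$
are arbitrary, and $\lambda_\pi\bmod\varpi$ may be Eisenstein. If $\pi$ is a principal
series at some $v\mid\ell$ of odd local degree, it has no classical transfer to
$D^\times$. Assertion (2) has the shape of Serre's theorem: both the level and the weight
are prescribed. With constant coefficients, (1) says that $\lambda_\pi$ is a point of the
completed Hecke algebra of $D^\times$ of tame level $K^\ell$:

\begin{cor}[Corollary A$'$ ($\ell$-adic Jacquet--Langlands transfer)]\label{corA}
For every $m$ there are $K'_\ell$ and $N$ such that $\lambda_\pi\bmod\ell^m$ factors
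through the action of $\T$ on
$\bigoplus_{j\leq r_2,\ a\leq N}H^j(S_{K^\ell K'_\ell},\cO/\varpi^a)$.
\end{cor}

The fields in A-2) are the invariant trace fields of arithmetic hyperbolic $3$-manifolds.
They include the complex cubic fields, over which Galois representations have not been
attached to general $\pi$. We deduce theorem A from a statement valid over all number
fields. For an imaginary quadratic field $M\not\subset F$, section \ref{sec-not} defines a
linear form $\cP_M$ on $\pi^\vee$, a period along the norm one torus of $FM/F$.

\begin{thm}[Theorem B]\label{thmB}
Let $F$ be any number field and let $\pi$ satisfy A-1). Assume that
\begin{itemize}
\item[A-3)] $\cP_M\neq0$ for some imaginary quadratic field $M\not\subset F$.
\end{itemize}
Then the conclusions of theorem A (1) and of corollary A$'$ hold for every $\ell$ which
does not split in $M$, and that of theorem A (2) holds for all but finitely many such
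$\ell$.
\end{thm}

We expect A-3) to be automatic, but we do not prove it for $r_2\geq2$. We also do not
treat the converse transfer, or torsion eigensystems of $\GL_2$ which do not lift to
characteristic zero.
\medskip

For $F=\Q$, the $\ell$-adic form of Serre's theorem is due to Howe \cite{Ho}. Ghitza
\cite{Gh} extended Serre's theorem to Siegel modular forms, and other Shimura varieties
have been treated since. These proofs evaluate an algebraic modular form on the
supersingular locus. For fields with one complex place, Calegari and Venkatesh \cite{CV}
compare the orders of torsion homology groups for different quaternion algebras by means
of analytic torsion, which does not separate Hecke eigenvalues.

Our argument runs as follows. Although there is no moduli variety, $A_0=\cO_F\otimes E_0$
has a deformation space if polarizations are ignored. The groups $\GL_2(F)$ and $D^\times$
act on $A_0^2$ by commuting quasi-isogenies, and their $\ell$-integral subgroups act on the
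universal deformation. A coherent cohomology class with prescribed residues at torsion
points is equivariant for both groups, and so defines a Hecke equivariant map from the
homology of the first to the cohomology of the second. To see that the image of $\pi$ is
non-zero, we restrict it to the stabilizer of a CM lift of $A_0$. This lift is algebraic,
so the result can be computed over $\C$: it is an $L$-value of $\pi$ times $\cP_M$. When
$r_2=1$, the period $\cP_M$ is an integral over a closed geodesic, and we let the geodesic
degenerate to a modular symbol.

The coherent class is a simple case of the Eisenstein--Kronecker class of Kings and Sprang
\cite{KS}. Its description by Gaussians follows ideas of Levin, used in \cite{KS}, and of
Bergeron, Charollois and Garc\'ia \cite{BCG}. The use of equivariant classes as theta
kernels is explained by Sharifi and Venkatesh \cite{SV}, and also underlies work announced
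by Kallal and Venkatesh on indefinite theta functions. For $F=\Q$ our kernel is
essentially the lift of Borisov and Gunnells \cite{BG}; see \cite{Xu}. Approximating
modular symbols by closed geodesics is a classical device. What we add to these ideas is
the action of $D^\times$ on the unpolarized supersingular deformation space.

\section{Notations}\label{sec-not}

Put $d=[F:\Q]=r_1+2r_2$, $n=k-2$ and $G=\GL_2$. The letter $\tau$ runs over the embeddings
$F\to\C$, and $w$ over the infinite places, each identified with one embedding. We write
$\A^\infty$ for the finite ad\`eles of $F$ and $\A^{\infty\ell}$ for those away from
$\ell$. The group $G(F)^+$ consists of the matrices whose determinant is positive at the
real places. The group $K_1(\fn)=\prod K_v$ consists of the elements of $G(\hat\cO_F)$ with
bottom row $(0,1)$ modulo $\fn$, and $K(\ell^m)\subset G(\cO_F\otimes\Z_\ell)$ is the
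principal congruence subgroup.

We say that $\pi$ has \emph{parallel weight} $k$ if $\pi=\pi_u\otimes|\det|^{k/2}$, where
$\pi_u$ is unitary, and $\pi_{u,w}$ is the discrete series of weight $k$ with central
character $\mathrm{sgn}^k$ for $w$ real, and is unitarily induced from
$((z/|z|)^{k-1},(z/|z|)^{1-k})$ for $w$ complex. Put
$$V=\bigotimes_\tau(\Sym^n\otimes\det)\circ\tau .$$
We view $v\in V$ as a polynomial $v(u)$ in row vectors $u_\tau$, of degree $n$ in each.

Let $M\subset\C$ be imaginary quadratic with $\cO_M=\Z[\theta]$, and assume that
$L=F\otimes M$ is a field. Extend each $\tau$ to $L$ by the identity on $M$, and write
$a_\tau$ for the image of $a$. Define $\rho:L\to M_2(F)$ by
$\rho(a)\binom1\theta=a\binom1\theta$, and put
$$T=\{a\in L\otimes\R:\ N_{L/F}\,a=1\}\simeq(S^1)^{r_1}\times(\C^\times)^{r_2},\qquad
\chi(a)=\prod_\tau a_\tau^k .$$
Thus $\chi_w(a)$ is $a^k$ for $w$ real and $(a/\bar a)^k$ for $w$ complex. The units of
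$L$ of relative norm one are cocompact in $T$, and $\chi=N_{L/M}^k$ has finite order on
them. So for a smooth form $\phi\in\pi^\vee$ the function
$a\mapsto\phi(\rho(a))\chi(a)$ on $T$ is invariant under a cocompact lattice. We define
$\cP_M(\phi)$ to be its mean value.

We shall use twice the following theorem of Rohrlich \cite{Ro}: \emph{for a cuspidal
representation $\sigma$ of $\GL_2$ over a number field and $s_0\in\C$, there are infinitely
many Hecke characters $\mu$ of finite order with $L(s_0,\sigma\otimes\mu)\neq0$.} We apply
it only to unitary $\sigma$ and $s_0\geq1/2$, where every local factor is finite and
non-zero.

\section{Preliminaries}

\subsection{Hecke operators}
Put $I=\cO[G(\A^{\infty\ell})/K^\ell]$. A double coset $\bigsqcup a_iK^\ell$ acts on $I$ by
$[g]\mapsto\sum[ga_i]$. Identify $D\otimes_F\A^{\infty\ell}$ with $M_2(\A^{\infty\ell})$.
By weak approximation, the orbifold cohomology of $S_K$ with coefficients in a
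$K_\ell$-module $W$ is
$$H^j(S_K,W)=\Ext^j_{\cO[D^\times\cap K_\ell]}(I,W),$$
and $\T$ acts on it through $I$. By Shapiro's lemma this is a finite sum of cohomology
groups of arithmetic groups $D^\times\cap gKg^{-1}$.

\subsection{Classes with prescribed residues}\label{sub-res}
Let $X$ be an abelian scheme of relative dimension $q\geq2$ over a noetherian ring $R$, and
put $\Omega=\Omega^q_{X/R}$. Let $C\subset X(R)$ be a finite subgroup of order invertible in
$R$. Let $Z$ be a $C$-stable finite union of disjoint sections, and $U=X\setminus Z$. We
write $(-)^\circ$ for the kernel of averaging over $C$.

\begin{lem}\label{lem-res}
The group $H^j(U,\Omega)^\circ$ vanishes for $j\neq q-1$, and the residue map
$H^{q-1}(U,\Omega)^\circ\to H^q_Z(X,\Omega)^\circ$ is bijective. The same is true for a
complex torus in the analytic topology.
\end{lem}
\begin{proof}
Translations act trivially on $H^*(X,\Omega)$, so $H^*(X,\Omega)^\circ=0$. Since $Z$ is
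locally cut out by a regular sequence of length $q$, we have $H^j_Z(X,\Omega)=0$ for
$j\neq q$. Apply the exact functor $(-)^\circ$ to the localization sequence.
\end{proof}

A section $x$ has a class $[x]\in H^q_x(X,\Omega)$, given in local coordinates by
$dz_1\wedge\dots\wedge dz_q/z_1\cdots z_q$. It is compatible with base change and \'etale
pull-back. Let $\varphi$ be a function on the sections in $Z$ whose $C$-averages vanish.
Let a group $\Gamma$ act on $X$, possibly moving $R$, and preserve $C$, $Z$ and $\varphi$.
By the lemma there is a unique equivariant class
$$\varepsilon(\varphi)\in H^{q-1}(\Gamma,\mathrm R\Gamma(U,\Omega)^\circ)$$
with residue $\sum\varphi(x)[x]$. By uniqueness it commutes with base change and with
passage to the analytic topology.

We need all these classes at once. Suppose that $R$ is an artinian local $\cO$-algebra with
residue field $\bar\F_\ell$. Let a group $\cG$ act $\cO$-linearly on $R$, and compatibly on
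$X$ by prime-to-$\ell$ quasi-isogenies. Let $\cV$ be the rational ad\`elic Tate module of
$X$ away from $\ell$. A compact open subgroup $\Lambda\subset\cV$ defines an isogenous
scheme $X_\Lambda$ whose prime-to-$\ell$ torsion is $\cV/\Lambda$. All $X_\Lambda$ have the
same formal group. Let $\Omega_N$ be the stalk of $\Omega$ at the origin modulo the $N$-th
power of the maximal ideal.

Fix distinct primes $p_0,p_1\neq\ell$. Let $\cS$ be the module of $\cO$-valued Schwartz
functions on $\cV$ which vanish on $\{x_{p_1}=0\}$ and have integral zero on every coset of
$\cV_{p_0}$. We regard a $\Lambda$-invariant $\varphi\in\cS$ as a function on the torsion
sections of $X_\Lambda$, and take for $C$ the $p_0^a$-torsion with $a$ large.

\begin{prop}\label{prop-kernel}
There is a class $\Theta\in\Ext^{q-1}_{\cO[\cG]}(\cS,\Omega_N)$, compatible with change of
$R$ and $N$, with the following property. If $\Gamma\subset\cG$ fixes $\Lambda$ and a
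$\Lambda$-invariant $\varphi\in\cS$, then the image of $\Theta$ in
$H^{q-1}(\Gamma,\Omega_N)$ defined by $\varphi$ is the restriction of
$\varepsilon(\varphi)$ to the origin.
\end{prop}
\begin{proof}
Consider pairs $(\Lambda,Z)$, where $Z\subset\cV$ is compact, $\Lambda$-stable and disjoint
from $\{x_{p_1}=0\}$. The schemes $X_\Lambda\setminus(Z/\Lambda)$ contain the origin and
form a cofiltered system with \'etale transition maps. Let $\cK$ be the inductive limit of
the global sections of their Godement resolutions of $\Omega$. By functoriality
$\cG\ltimes\cV_{p_0}$ acts on the complex $\cK$, and restriction to the origin is a
$\cG$-map $\cK\to\Omega_N$.

The action of $\cV_{p_0}$ is smooth and $p_0\in\cO^\times$. Hence the functor $(-)^\circ$,
now the kernel of the map to $\cV_{p_0}$-coinvariants, is exact. By lemma \ref{lem-res},
$\cK^\circ$ has cohomology only in degree $q-1$, and
$\varphi\mapsto\sum\varphi(x)[x]$ defines a $\cG$-map $\cS\to H^{q-1}(\cK^\circ)$. Let
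$\Theta$ be the composite
$$\cS[1-q]\to H^{q-1}(\cK^\circ)[1-q]\simeq\cK^\circ\to\Omega_N$$
in the derived category of $\cO[\cG]$-modules. The stated property follows from the
uniqueness of $\varepsilon(\varphi)$.
\end{proof}

\subsection{A differential form}
Let $X$ be a quotient of $\C^q$ by a lattice, with $\Gamma$ acting linearly. Let $\cH$ be a
contractible manifold of positive definite hermitian forms $Q$ on $\C^q$, stable under
$\Gamma$ and $\R_{>0}$. Put $u_i=\partial Q/\partial z_i$, so that $Q(z)=\sum u_iz_i$. On
$\C^q\times\cH$ we use forms in the $d\bar z_i$ and the differentials on $\cH$, with the
operator $\bd=\bar\partial+d_\cH$. The corresponding complex on $U\times\cH/\R_{>0}$
computes $\mathrm R\Gamma(U,\cO_U)$. Put
$$\Phi(z)=e^{-Q(z)}\,\bd u_1\wedge\dots\wedge\bd u_q .$$

\begin{lem}\label{lem-form}
View $\varphi$ as a periodic function on $\C^q$. Up to a non-zero constant depending only
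on $q$, the class $\varepsilon(\varphi)$ is represented by the fibre integral
$$\int_{\R_{>0}}\sum_x\varphi(x)\,\Phi(z-x)\otimes dz_1\wedge\dots\wedge dz_q .$$
\end{lem}
\begin{proof}
The form $\Phi$ is $\bd$-closed because $\bd Q=\sum z_i\bd u_i$, and $\Phi\otimes dz$ is
invariant under linear changes of coordinates. Replace $Q$ by $yQ$. The sum and its
derivatives decay rapidly on $U$ as $y\to\infty$. They decay rapidly on $X$ as $y\to0$, by
Poisson summation, since $\varphi$ has mean zero. So the integral is a closed
$\Gamma$-invariant form on $U\times\cH/\R_{>0}$ whose $C$-average vanishes.

By lemma \ref{lem-res} it remains to compute its residues for one fixed $Q$. The fibre
integral of $\Phi$ itself is the Bochner--Martinelli form
$$(q-1)!\,Q(z)^{-q}\sum_i(-1)^{i-1}u_i\bigwedge_{j\neq i}\bar\partial u_j,$$
whose residue is a universal non-zero multiple of $[0]$. Near $x\in Z$ our form differs
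from $\varphi(x)$ times a translate of this one by a smooth closed form.
\end{proof}

\section{Proof of theorem B}

Fix $M$ as in A-3), and a prime $\ell$ which does not split in $M$.

\subsection{Auxiliary data}\label{sub-data}
By Rohrlich's theorem, choose $\mu$ of finite order with
$L(\frac{k-1}2,\pi_u\otimes\mu^{-1})\neq0$. Choose places $v_0,v_1$, of distinct residue
characteristics $p_0,p_1\neq\ell$, where $\pi$ and $\mu$ are unramified. As $\pi_{v_0}$ is
infinite dimensional, there is a spherical Hecke function $\psi$ at $v_0$, with algebraic
integer values, such that
$$\lambda_\pi(\psi)\neq0,\qquad\int\psi(g)\,\mu(\det g)\,|\det g|^2\,dg=0 .$$
Let $\delta=\diag(1,\nu_0)$, where $\nu_0\in(\A^{\infty\ell})^\times$ generates $\fn$ away
from $\ell$. Then $\delta^{-1}K^\ell\delta={}^tK^\ell$. Define
$\varphi=\prod_{v\nmid\ell}\varphi_v$ on $M_2(\A^{\infty\ell})$ by
$$\varphi_v=\begin{cases}
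\mu_v(\det)\,1_{K_v\delta_v}&\text{if $v=v_1$, or $\pi_v$ or $\mu_v$ is ramified},\\
\mu_v(\det)\,\psi&\text{if $v=v_0$},\\
1_{M_2(\cO_{F_v})}&\text{otherwise.}\end{cases}$$
For $\kappa,\kappa'\in K^\ell$ we have
\begin{equation}\label{eq-eqv}
\varphi(\kappa\,x\,{}^t\kappa')=\mu(\det\kappa\kappa')\,\varphi(x).
\end{equation}

Let $\phi^\ell$ be the newvector of $\pi^\vee$ away from $\ell\infty$. Its translates span
that part of $\pi^\vee$. So by A-3) there are a vector $\phi_\ell$ at $\ell$ and
$g_0\in G(\A^{\infty\ell})$ such that
\begin{equation}\label{eq-P}
\phi_\infty\mapsto\cP_M(\phi_\infty\otimes\phi_\ell\otimes g_0\phi^\ell)
\quad\text{is non-zero on }\pi^\vee_\infty .
\end{equation}
Put $g'={}^t(g_0\delta)^{-1}$. Let $m\geq0$ be minimal such that $K(\ell^m)$ fixes
$\phi_\ell$ and $\mu_\ell\circ\det$ is trivial on it. Let $K_\ell\subset K^0_\ell$ be the
kernel of $\mu_\ell\circ\mathrm{Nrd}$, and put
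$$\cG_1=G(F)^+\cap K(\ell^m),\qquad\cG_2=D^\times\cap K_\ell,\qquad\cG=\cG_1\times\cG_2 .$$

\subsection{Construction of the eigenclass}\label{sub-class}
Let $E$ be an elliptic curve over a number field in $\C$, with good reduction everywhere and
$E(\C)\simeq\C/\cO_M$. We regard it as a curve over $\cO$. Its reduction $E_0$ is
supersingular, and we take $\cO_B=\End E_0$. Put $A=\cO_F\otimes E$. Its reduction $A_0$
has $\End_{\cO_F}A_0=\cO_B\otimes\cO_F$.

Let $\cR$ be the complete noetherian local $\cO$-algebra classifying deformations of the
$\ell$-divisible group $A_0[\ell^\infty]$ with its $\cO_F$-action. The group $K_\ell^0$ acts
on $\cR$ and on the universal group. Put $\cR_N=\cR/\mathfrak m_\cR^N$. By the Serre--Tate
theorem \cite[1.2.1]{Ka}, deforming an abelian scheme over an artinian ring is equivalent
to deforming its $\ell$-divisible group. So we get abelian schemes $A_N$ over $\cR_N$, on
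which $\cG_2$ acts semilinearly by prime-to-$\ell$ quasi-isogenies. The group $\cG$ acts on
$A_N^2$, which has dimension $q=2d$.

We apply proposition \ref{prop-kernel} to $A_N^2$. The module $\Omega_N$ has finite length
and is killed by $\varpi^N$. The action of $\cG_2$ on it extends to $K_\ell$, and this
action is smooth. Indeed, by Drinfeld's rigidity lemma \cite[1.1.3]{Ka}, a fixed power of
$\ell$ times any endomorphism of $A_0[\ell^\infty]$ lifts to $\cR_N$, and every
infinitesimal neighbourhood of the origin is killed by a power of $\ell$.

The basis $1,\theta$ of $H_1(A(\C),\Q)=L$ gives an isomorphism
$D\otimes_F\A^{\infty\ell}\simeq M_2(\A^{\infty\ell})$. It also identifies $\cV$ with
$M_2(\A^{\infty\ell})$, on which $(\gamma_1,\gamma_2)\in\cG$ acts by
$x\mapsto\gamma_1x\,{}^t\gamma_2$. The choices at $v_0$ and $v_1$ give $\varphi\in\cS$.
Define
$$\alpha:I\otimes I\to\cS,\qquad
\alpha([g_1]\otimes[g_2])(x)=\mu(\det g_1g_2)\,\varphi(g_1^{-1}x\,{}^tg_2^{-1}).$$
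This is well defined by \eqref{eq-eqv}. It is $\cG$-equivariant because
$\mu_\infty\mu_\ell$ is trivial on the determinants of elements of $\cG_1$ and $\cG_2$.

\begin{lem}\label{lem-hecke}
We have $\alpha\circ(t\otimes1)=\alpha\circ(1\otimes t)$ for $t\in\T$.
\end{lem}
\begin{proof}
Let $v\nmid\fn\ell$. By elementary divisors, a function on $M_2(F_v)$ satisfying
\eqref{eq-eqv} is invariant under transposition. If $t=\bigsqcup a_iK_v$, this applies to
$\varphi_v$ and to $\sum\mu(\det a_i)\varphi_v(a_i^{-1}x)$. So the latter function equals
$\sum\mu(\det a_i)\varphi_v(x\,{}^ta_i^{-1})$.
\end{proof}

Put $X=A^2$ over $\cO$. A generator of $\Lie E$ identifies $\Lie X$ with
$\cO_F^2\otimes\cO$, and $V$ with a subspace of
$(\Sym^{nd}\Lie X\otimes\det\Lie X)\otimes\C$. Its intersection with
$\Sym^{nd}\Lie X\otimes\det\Lie X$ is a $\cG_1$-stable lattice $V_\cO$. Put
$$W_N=(\Omega_N\otimes V_\cO)_{\cG_1},\qquad i=q-1-r_2=2r_1+3r_2-1,$$
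where $K_\ell$ acts trivially on $V_\cO$. For $c\in H_i(\cG_1,I\otimes V_\cO)$, the slant
product of $\alpha^*\Theta\in\Ext^{q-1}_{\cO[\cG]}(I\otimes I,\Omega_N)$ with $c$ is a class
$$\xi_N(c)\in\Ext^{r_2}_{\cO[\cG_2]}(I,W_N)=H^{r_2}(S_K,W_N).$$
These classes are compatible in $N$, and lemma \ref{lem-hecke} gives
\begin{equation}\label{eq-hecke}
t\,\xi_N(c)=\xi_N(tc).
\end{equation}

\subsection{Evaluation at the CM lift}
Let $y\in X[\ell^m](\cO)$ be the point given by the scalar matrix $-\ell^{-m}$. It lies in
the formal group, as $E_0$ is supersingular. Let $\cU$ be a torsion-free subgroup of finite
index in the units of $\cO_F\otimes\cO_M$ of relative norm one. We take it so small that it
lies in $\cG_2$, fixes $y$ and $[g']$, and is killed by $\chi$. It has rank $r_2$, and it
fixes the homomorphism $\cR\to\cO$ defined by $A$. We shall shrink $\cU$ when convenient.

Given a top form on the universal formal group and $v\in V_\cO$, specialize the form to
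$X$, apply $v$ as an invariant differential operator from top forms to functions, and
evaluate at $y$. The operator has order $nd$, so we obtain a $\cU$-invariant map
$$\ev:W_N\to\cO/\varpi^{N-nd}\qquad(N>nd).$$

Let $g_j$ represent $\cG_1\backslash G(\A^{\infty\ell})/K^\ell$, with stabilizers
$\Gamma_j$. Write $c=(c_j)$ with $c_j\in H_i(\Gamma_j,V_\cO)$, and put
$\varphi_j=\alpha([g_j]\otimes[g'])$. The class $\varepsilon(\varphi_j)$ is defined over
$\cO$ for the group $\Gamma_j\times\cU$. Differentiating it at $y$ gives
$\ev\,\varepsilon(\varphi_j)\in H^{q-1}(\Gamma_j\times\cU,V_\cO^\vee)$. Put
\begin{equation}\label{eq-per}
\Per(c)=\sum_j\langle\ev\,\varepsilon(\varphi_j),\ c_j\times[\cU]\rangle\in\cO .
\end{equation}
By proposition \ref{prop-kernel} and base change, restricting $\xi_N(c)$ to $\cU$ at the
coset $[g']$ gives
\begin{equation}\label{eq-cong}
\langle\ev\,\xi_N(c),[\cU]\rangle\equiv\pm\Per(c)\pmod{\varpi^{N-nd}} .
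\end{equation}

\begin{prop}\label{prop-per}
The linear form $\Per$ is non-zero on the $\lambda_\pi$-eigenspace of
$H_i(\cG_1,I\otimes V_\cO)\otimes\C$.
\end{prop}

The proof occupies the next two subsections. We write $\sim$ for equality up to a non-zero
constant and, when $s$ is present, a factor $a^s$ with $a>0$.

\subsection{Unfolding}
The universal cover of $X(\C)$ is $\bigoplus_\tau\C^2$, and $x\in M_2(F)$ corresponds to the
point $z(x)=(\tau(x)\binom1\theta)_\tau$. Let $\cH_1$ be the space of tuples $h=(h_w)$ of
positive definite $2\times2$ matrices, real symmetric or hermitian according to $w$, with
the action $g\cdot h=(g^*)^{-1}hg^{-1}$. Let $\cH_2=\R_{>0}^{r_2}$, on which $a\in T$ acts
by $t_w\mapsto|a_w|^{-2}t_w$. We use lemma \ref{lem-form} with $\cH=\cH_1\times\cH_2$ and
$$Q(z)=\sum_{w\text{ real}}z_w^*h_wz_w+
\sum_{w\text{ complex}}\bigl(t_w\,z_w^*h_wz_w+t_w^{-1}z_{\bar w}^*\bar h_wz_{\bar w}\bigr).$$
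For fixed $z$, let $\Psi(z)$ be the $V^\vee$-valued form
$v\mapsto e^{-Q(z)}v(u)\,du_1\wedge\dots\wedge du_q$ on $\cH$. Directly from the definition,
\begin{equation}\label{eq-psi}
\Psi(gz;gh,t)=g\Psi(z;h,t),\qquad\Psi(az;h,at)=\chi(a)^{-1}\Psi(z;h,t).
\end{equation}
Extend $\varphi$ to $M_2(\A^\infty)$ by the characteristic function of
$\ell^{-m}+M_2(\cO_F\otimes\Z_\ell)$, and put
$$Y=G(F)^+\backslash\bigl(\cH_1\times G(\A^\infty)/K^\ell K(\ell^m)\bigr),\qquad
\vartheta=\mu(\det g)\sum_{x\in M_2(F)}\varphi(g^{-1}xg_0\delta)\,\Psi(z(x)).$$
The $u_i$ are antiholomorphic in $z$, so differentiating $\Phi$ by $v$ multiplies it by
$\pm v(u)$. By lemma \ref{lem-form}, the classes $\ev\,\varepsilon(\varphi_j)$ are therefore
represented, up to one common constant, by the form $\int_{\R_{>0}}\vartheta$ on
$Y/\R_{>0}\times\cU\backslash\cH_2$.

Let $\nu=|\det g|^{-1}\prod_w(\det h_w)^{[F_w:\R]/2}$, a function on $Y$. Both $\varphi$ and
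its Fourier transform vanish at $0$. By Poisson summation, for each $a>0$ the form
$\vartheta$ is bounded by $\min(\nu,\nu^{-1})^a$ times a function of moderate growth on
$Y/\R_{>0}$.

In \ref{sub-inf} we specify a $1$-cocycle with values in $\pi^\vee_w\otimes V_w$ for each
$w$. Together with $\phi_\ell\otimes\phi^\ell$, these give a closed, rapidly decreasing,
$V$-valued form $\eta$ of degree $r_1+r_2$ on $Y/\R_{>0}$. This space has dimension
$i+r_1+r_2$. By Borel \cite{Bo}, rapidly decreasing forms compute cohomology with compact
support, and forms of moderate growth compute ordinary cohomology. So there is a complex
homology class $c$ of degree $i$ with $\langle\beta,c\rangle=\int\eta\wedge\beta$ for all
closed $\beta$ of moderate growth. The adjoint of $t\in\T$ acts on $\pi^\vee$ by
$\lambda_\pi(t)$, hence $tc=\lambda_\pi(t)c$. Moreover $\Per(c)\sim P(0)$, where
$$P(s)=\int_{Y\times\cU\backslash\cH_2}\nu^s\,\eta\wedge\vartheta$$
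is entire by the bound above.

Only invertible $x$ contribute to $\vartheta$, by the choice of $\varphi_{v_1}$. For
$\operatorname{Re}s\gg0$ we may unfold, since cusp forms in $\pi_u^\vee$ are bounded. After
the substitution $g\mapsto xg_0\delta g^{-1}$, the integral over $G(\A^\infty)$ becomes the
operator
$$\int\varphi(g)\,\mu^{-1}(\det g)\,|\det g|^s\,\pi^\vee(g^{-1})\,dg$$
applied to $\phi_\ell\otimes\phi^\ell$. Where $\varphi_v=1_{M_2(\cO_{F_v})}$, it acts by
$L(s-\frac12,\pi_v\otimes\mu_v^{-1})$, by the unramified computation of Godement and Jacquet
\cite{GJ}. At $v_0$ it acts by an entire function equal to $\lambda_\pi(\psi)$ at $s=0$. At
the other places it is $\sim\pi^\vee(\delta_v^{-1})$, with $\delta_v=1$ for $v\mid\ell$.
Thus
$$P(s)=Z(s)\sum_{x\in G(F)^+\backslash G(F)}
\int_{\cH_1\times\mathcal D}\mu(\det x^\infty)\,\nu(h,xg_0)^s\,\eta(h,xg_0)\wedge\Psi(z(x)),$$
where $\mathcal D$ is a fundamental domain for $\cU$ in $\cH_2$. Here $Z$ is entire, and
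$Z(0)\sim L(\frac{k-1}2,\pi_u\otimes\mu^{-1})\neq0$.

Consider the term $x=1$. Let $a\in T$ act on $\cH$ by $(\rho(a),a^{-1})$; this pair fixes
$z(1)$. For $\cU$ small, the integrand is $\cU$-invariant. By \eqref{eq-psi} we may then
average over $\cU\backslash T$, and so replace $\eta(h,g_0)$ by its component $\bar\eta$
satisfying
\begin{equation}\label{eq-bar}
\rho(a)^*\bar\eta=\chi(a)^{-1}\rho(a)\bar\eta .
\end{equation}
The form $\bar\eta$ is obtained by applying the functional \eqref{eq-P} to our cocycles.

At a real place, $\pi_w^\vee$ is the sum of two representations of $\SL_2(\R)$, whose weights
have opposite signs. We take the cocycle in the summand where $\rho$ has the eigencharacter
$\chi_w^{-1}$. If $\det x$ is negative at $w$, then $x\rho x^{-1}$ has the opposite
orientation, and the corresponding average vanishes. So only $x=1$ contributes.

We shall see that at each $w$ the continuous functionals on $\pi_w^\vee$ transforming by
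$\chi_w^{-1}$ form a line. By \eqref{eq-P}, $\bar\eta$ is then a non-zero multiple of a
product of local forms $\bar\eta_w$. Using invariance under $T$ to put $t=1$, we get
\begin{equation}\label{eq-fact}
P(s)\sim Z(s)\prod_wJ_w(s),
\end{equation}
where $J_w(s)$ is the integral over $h_w$.

\subsection{The infinite places}\label{sub-inf}
\begin{lem}\label{lem-inf}
Each $J_w(s)$ extends holomorphically to $\operatorname{Re}s>0$, and has a finite non-zero
limit as $s\to0$ through positive values.
\end{lem}
\begin{proof}
We use the basis $e_1=\binom1\theta$, $e_2=\binom1{\bar\theta}$ of $\C^2$, in which
$\rho(a)=\diag(a,a^{-1})$.

\emph{Real places.} The functional is the projection to a line of extreme weight, so it is
unique up to scalars. We have $h=\mat\alpha b{\bar b}\alpha$ with $|b|<\alpha$, and
$u=(\alpha,b)$. Put $b/\alpha=2\bar\zeta/(1+|\zeta|^2)$ with $|\zeta|<1$. Then
$e_1-\zeta e_2$ is isotropic for the symmetric form $h$, and $\rho(a)$ multiplies $\zeta$ by
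$a^{-2}$. We use the Eichler--Shimura cocycle, which produces forms
$f(\zeta)(e_1-\zeta e_2)^n\,d\zeta$ with $f$ holomorphic. By \eqref{eq-bar}, $f$ is
constant, and it is non-zero. Pairing with $e^{-\alpha}v(u)\,d\alpha\wedge db$ gives
$$J_w(s)\sim\Gamma(s+k)\int_{|\zeta|<1}
\Bigl(\frac{1-|\zeta|^2}{1+|\zeta|^2}\Bigr)^{n+s}
\frac{i\,d\zeta\wedge d\bar\zeta}{(1+|\zeta|^2)^2},$$
and the claim follows.

\emph{Complex places.} Let $\mathcal E$ be the space of distributions on the non-zero row
vectors $\xi\in\C^2$ which are homogeneous of bidegree $(n,n)$. It contains $V_w$, the
polynomials of this bidegree. As a representation of $\SL_2(\C)$, the continuous dual of
$\pi_w^\vee$ is $\mathcal E/V_w$ \cite[Ch.~III]{GGV}. Let $\Pi_h:\mathcal E\to V_w$ be the
orthogonal projection on the sphere $\xi h^{-1}\xi^*=1$. It is equivariant in $h$ and is the
identity on $V_w$. So $d_h\Pi_h$ is a cocycle with values in $\pi^\vee_w\otimes V_w$, and it
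is the one we use.

The characters $\chi_w^{\pm1}$ do not occur in $V_w$, because $k>n$. Hence our functional
lifts to $\sigma\in\mathcal E$ with
$\sigma(a^{-1}\xi_1,a\xi_2)=\chi_w(a)^{-1}\sigma(\xi)$. Where $\xi_1\xi_2\neq0$, this forces
$\sigma$ to be a multiple of
$$\xi_1^{n+1}\,\bar\xi_1^{-1}\,\xi_2^{-1}\,\bar\xi_2^{\,n+1},$$
which is bounded on the sphere. Distributions supported on the axes transform by non-unitary
characters. This proves uniqueness, and we may take $\sigma$ to be the function above. Then
$\bar\eta_w=d(\Pi_h\sigma)$.

Write $h=\mat\alpha b{\bar b}\beta$, and use the conjugate basis at $\bar w$. Then
$u_w=t(\alpha,b)$ and $u_{\bar w}=t^{-1}(b,\beta)$. The product of the four $du_i$ is
$\pm2b\,db\wedge d\alpha\wedge d\beta\wedge dt/t$. Let $f(\alpha,\beta,b)$ be the value of
the polynomial $\Pi_h\sigma$ when $(\alpha,b)$ is substituted for $\xi$ and $(b,\beta)$ for
$\bar\xi$. These arguments do not involve $\bar b$, so
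$$J_w(s)\sim\int_{|b|^2<\alpha\beta}e^{-\alpha-\beta}(\alpha\beta-|b|^2)^s\,
d(f\,b\,db)\wedge d\alpha\wedge d\beta .$$
By homogeneity and \eqref{eq-bar},
$f(\alpha,\beta,b)=(\alpha\beta)^nf(1,1,b/\sqrt{\alpha\beta})$. Integration by parts now
gives
$$J_w(s)\sim\Gamma(s+k)^2\cdot s\int_0^1(1-r)^{s-1}p(r)\,dr,\qquad
p(r)=\oint_{|b|^2=r}f(1,1,b)\,b\,db .$$
It suffices to prove that $p(r)\to2\pi i$ as $r\to1$.

Put $\epsilon=(1-|b|^2)^{1/2}$ and $\xi=(\bar b+\epsilon\zeta,1)$, so that
$\xi h^{-1}\xi^*=1+|\zeta|^2$. In this coordinate $\Pi_h$ is the orthogonal projection to the
polynomials of degree at most $n$ in each of $\zeta$ and $\bar\zeta$, for the fixed measure
$(1+|\zeta|^2)^{-2n-2}|d\zeta|^2$. We have $|\sigma(\xi)|\leq(1+|\zeta|)^n$. By dominated
convergence, $\sigma(\xi)-\bar b^{\,n+1}/b$ tends to zero in $L^2$ as $|b|\to1$. Finally,
$f(1,1,b)$ is $b^n$ times the value of the projection at
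$(\zeta,\bar\zeta)=(\epsilon/b,0)$. Hence $f(1,1,b)-\bar b/b\to0$ uniformly, and
$p(r)\to\oint_{|b|=1}\bar b\,db=2\pi i$.
\end{proof}

Letting $s\to0$ in \eqref{eq-fact} gives $P(0)\neq0$. This proves proposition
\ref{prop-per}.

\subsection{End of the proof}
The module $H_i(\cG_1,I\otimes V_\cO)$ is finitely generated. After enlarging $\cO$ and
multiplying by a power of $\varpi$, proposition \ref{prop-per} gives an integral class $c$
with $tc=\lambda_\pi(t)c$ and $\Per(c)\neq0$. By \eqref{eq-hecke} and \eqref{eq-cong}, the
classes $\xi_N=\xi_N(c)$ satisfy (1) with $e=nd+\operatorname{ord}_\varpi\Per(c)$.

For the corollary, let $K'_\ell$ be the kernel of the action of $K_\ell$ on $W_N$. Suppose
that $t$ kills $H^j(S_{K^\ell K'_\ell},\cO/\varpi^a)$ for $j\leq r_2$ and $a\leq N$. Then it
kills $H^j(S_{K^\ell K'_\ell},W_N)$ for $j\leq r_2$. By the Hochschild--Serre spectral
sequence, $t^{r_2+1}$ kills $\xi_N$. So $\lambda_\pi(t)^{r_2+1}\in\varpi^{N-e}\cO$, and it
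suffices to take $N$ large.

For (2), we make the choices of \ref{sub-data} once, without reference to $\ell$. We use the
newvector at every finite place, and allow $g_0\in G(\A^\infty)$. Choose the $g_j$ and $\cU$
likewise. The proof of proposition \ref{prop-per} gives a class $c$, with coefficients in a
number field, which has the eigenvalues of $\pi$ at all $v\nmid\fn$ and satisfies
$\Per(c)\neq0$. For some number field $F'$ and integer $N_0$, the class $c$, the generator of
$\Lie E$ and the finitely many torsion sections in \eqref{eq-per} are defined over
$\cO_{F'}[1/N_0]$. By \ref{sub-res}, $\Per(c)$ lies in this ring and commutes with base
change. After enlarging $N_0$, it is a unit and $c$ is an eigenclass over this ring.

For almost all $\ell$ inert in $M$, these data are of the form considered above, with $m=0$
and $K_\ell=K^0_\ell$. Take $\ell$ unramified in $F$. Then $K_\ell^0$ acts by a scalar on each
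$\tau$-component of $\Lie A_0$. It follows that for $N=nd+1$ the map
$\ev:W_N\to\bar\F_\ell$ is $K^0_\ell$-equivariant, if the target is given the character
$\bar\omega^k$. By \eqref{eq-cong}, the eigenclass $\ev\,\xi_N(c)$ is non-zero. This proves
theorem B. \qed

\section{Non-vanishing of the period}

\begin{prop}\label{prop-nv}
If $r_2=1$, then $\cP_M\neq0$ for every imaginary quadratic field $M\not\subset F$.
\end{prop}

Let $w$ be the complex place, index the real places by $j$, and put
$a(y)=\diag(y,y^{-1})\in\SL_2(\C)$. Consider the $K_\infty$-finite forms $\phi\in\pi^\vee$
which are holomorphic of weight $k$ at the real places, and satisfy
$\phi(g\,a(y))=y^{-2k}\phi(g)$ for $|y|=1$. Each gives in the usual way a function $f(z,g)$,
where $z$ lies in a product of $r_1$ upper half planes and $g\in\SL_2(\C)$. This function is
holomorphic in $z$, and
$$f(\gamma z,\gamma g)=\prod_j(c_jz_j+d_j)^k\,f(z,g)$$
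for $\gamma=\mat{*}{*}cd$ in a principal congruence subgroup $\Gamma(\mathfrak a)$. Since
$\phi$ is cuspidal,
\begin{equation}\label{eq-decay}
f(z,a(y)g)=O(\min(y,y^{-1}))\qquad(y>0),
\end{equation}
uniformly for $z$ and $g$ in compact sets. Put
$$\mathcal J(z,g)=\int_0^\infty f(z,g\,a(y))\,\frac{dy}y\qquad
\text{for $g=1$ or $g=\mathsf w=\mat0{-1}10$}.$$
These are holomorphic functions of $z$.

\subsection{Modular symbols}
\begin{lem}\label{lem-symbol}
For some $\phi$ as above, $\mathcal J(z,1)$ is not identically zero.
\end{lem}
\begin{proof}
The group $F_w^\times$ is closed in the id\`ele class group, so there is a Hecke character
$\mu'$ with $\mu'_w(y)=y^k$. Then $\pi^\vee\otimes\mu'$ is unitary. After a twist of finite
order, Rohrlich's theorem gives $L(\frac12,\pi^\vee\otimes\mu')\neq0$. For a pure tensor
$\phi$, the Hecke integral
$$\int_{F^\times\backslash\A_F^\times}\phi(\diag(y,1))\,\mu'(y)\,d^\times y$$
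is the product of a partial $L$-value at $\frac12$ and finitely many convergent local
integrals \cite[\S11]{JL}. Each local integral is non-zero on some vector. At a real place
the holomorphic vector gives a value of the Gamma function. At $w$ the local integral is
non-zero on a $K_\infty$-finite vector, and by equivariance only its component of the
required weight contributes. So the Hecke integral is non-zero for one of our $\phi$.

Integrate over $F_w^\times$ first, using representatives with all $y_j>0$. The inner integral
is a multiple of $\mathcal J((iy_j)_j,1)$ for the translate of $\phi$ by
$\diag(y^\infty,1)$. One of these is therefore non-zero.
\end{proof}

\subsection{Degeneration of closed geodesics}
\begin{proof}[Proof of proposition \ref{prop-nv}]
Suppose that $\cP_M=0$. By the Skolem--Noether theorem, the mean of
$\phi(\rho'(a)g)\chi(a)$ over $T$ then vanishes for every $F$-embedding $\rho':L\to M_2(F)$
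and every $g\in G(\A_F)$. Take $\phi$ as in lemma \ref{lem-symbol}.

Fix a unit $\epsilon_0\in T$ with $\chi(\epsilon_0)=1$ and $|\epsilon_{0,w}|>1$. Let
$c\in\mathfrak a$ be non-zero, and let $\epsilon$ be a positive power of $\epsilon_0$
congruent to $1$ modulo $c\mathfrak a$. Put
$$b=\frac{\epsilon+\epsilon^{-1}-2}c\in\mathfrak a,\qquad
\gamma=\mat1b01\mat10c1\in\Gamma(\mathfrak a).$$
The trace of $\gamma$ is $\epsilon+\epsilon^{-1}$, so there is an embedding $\rho'$ with
$\rho'(\epsilon)=\gamma$. Suppose that every $z_j=(\epsilon_j-1)/c_j$ has positive imaginary
part. Then $\gamma$ fixes $z$, and $c_jz_j+1=\epsilon_j$. Put $\lambda=\epsilon_w$ and
$$g=(1+\lambda^{-1})^{-1/2}
\begin{pmatrix}1&(\lambda^{-1}-1)/c_w\\c_w/(\lambda-1)&1\end{pmatrix}\in\SL_2(\C).$$
Then $g^{-1}\gamma g=a(\lambda)$. The weights of $\phi$ cancel $\chi$ on the maximal compact
subgroup of $T$, so the vanishing of the mean says that
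\begin{equation}\label{eq-closed}
\int_{|c_w|^{-1}\beta^{-1/2}}^{\beta^{1/2}}f(z,g\,a(y))\,\frac{dy}y=0,\qquad
\beta=|\lambda/c_w| .
\end{equation}
Put
$$g_1=\mat10{c_w}1\,g\,a(c_w)^{-1}=(1+\lambda^{-1})^{-1/2}
\begin{pmatrix}1/c_w&\lambda^{-1}-1\\ \lambda/(\lambda-1)&c_w/\lambda\end{pmatrix}.$$
Cut the integral \eqref{eq-closed} at $y=|c_w|^{-1/2}$, and apply $\mat10c1$ to the lower
part. With $z'_j=z_j/\epsilon_j$, we obtain
\begin{equation}\label{eq-two}
\int_{|c_w|^{-1/2}}^{\beta^{1/2}}f(z,g\,a(y))\,\frac{dy}y
+\Bigl(\frac{c_w}{|c_w|}\Bigr)^{-2k}\prod_j\epsilon_j^{-k}
\int_{\beta^{-1/2}}^{|c_w|^{1/2}}f(z',g_1a(y))\,\frac{dy}y=0 .
\end{equation}

We now choose a sequence of pairs $(c,\epsilon)$. Let $\mathcal T$ be the identity component
of the closure of $\epsilon_0^\Z$ in $(S^1)^{r_1}$. No $\epsilon_{0,j}$ is a root of unity, so
$\mathcal T$ contains a point $(\zeta_j)$ with all $\zeta_j\neq\pm1$. For every $N\geq1$,
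this point is a limit of arbitrarily large powers of $\epsilon_0^N$. Take real numbers $x_j$
with the signs of $\operatorname{Im}\zeta_j$, and any $\omega\in S^1$.

The subgroup $\mathfrak a+F_w$ is dense in $F\otimes\R$, and $(F\otimes\R)/\mathfrak a$ is
compact. So for each neighbourhood of $(x_j)$, every disc of large enough radius in $F_w$
contains some $c_w$ with $c\in\mathfrak a$ and $(c_j)$ in that neighbourhood. Choosing first
$c$ and then $\epsilon$, we can therefore arrange
$$c_j\to x_j,\quad|c_w|\to\infty,\quad c_w/|c_w|\to\omega,\quad
\epsilon_j\to\zeta_j,\quad\beta\to\infty .$$
Then $g\to1$ and $g_1\to\mathsf w$. On the respective ranges of integration in
\eqref{eq-two}, the matrices $a(y)^{-1}g\,a(y)$ and $a(y)\,g_1a(y)$ stay bounded. By
\eqref{eq-decay} and dominated convergence,
$$\mathcal J(z,1)+\omega^{-2k}\prod_j\zeta_j^{-k}\,\mathcal J(z',\mathsf w)=0,\qquad
z_j=\frac{\zeta_j-1}{x_j},\quad z'_j=\frac{z_j}{\zeta_j}.$$
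As $\omega$ is arbitrary, $\mathcal J(z,1)=0$. When the $x_j$ vary, $z$ runs over a product of
rays. So the holomorphic function $\mathcal J(z,1)$ vanishes identically, contrary to the
choice of $\phi$.
\end{proof}

\section{Proof of theorem A}

Given $\ell$, choose an imaginary quadratic field $M\not\subset F$ in which $\ell$ is inert.
By proposition \ref{prop-nv}, condition A-3) holds for $M$. Theorem B then gives theorem A (1)
and corollary A$'$.

For (2), take $a$ linearly disjoint imaginary quadratic fields, none contained in $F$.
Theorem B applies to each. Apart from finitely many primes, (2) can thus fail only at primes
which split in all $a$ fields. These have density $2^{-a}$, and $a$ is arbitrary. \qed

\end{document}
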